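\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\vf}{\varphi}
\newcommand{\al}{\alpha}
\newcommand{\cL}{\mathcal L}
\newcommand{\fn}{\mathfrak n}

\begin{document}
\title[K\"ahler manifolds and rank one symmetric spaces]{K\"ahler manifolds quasi-isometric to rank one symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that complex hyperbolic space is the only symmetric space of rank one and noncompact type that is quasi-isometric to a uniformly contractible K\"ahler manifold of bounded geometry. No group action, boundary, or sign of the curvature is assumed. In particular, the quaternionic hyperbolic spaces, the octonionic plane and the real hyperbolic spaces of dimension at least three are not biLipschitz to any K\"ahler manifold of bounded curvature. The obstruction is a vanishing theorem for unreduced $L^p$-cohomology in every degree other than the middle one, with the optimal range of exponents. The proof changes the K\"ahler metric by means of the complex Monge--Amp\`ere equation and then applies a weighted form of the K\"ahler identities.
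\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $D\subset\C^n$, $n\ge2$, be a smooth strongly pseudoconvex domain. Balogh and Bonk \cite{BB} showed that the Kobayashi distance of $D$ is Gromov hyperbolic, and that its geometry at infinity is the subRiemannian geometry of the Levi form. Capogna and Le Donne \cite{CL} used this description to derive Fefferman's extension theorem along the lines of Mostow rigidity. In both works the Heisenberg geometry at infinity is read off from a smooth boundary that is given in advance. One may ask whether it is forced by the K\"ahler condition alone. Could a K\"ahler manifold have, for instance, the round conformal sphere or the quaternionic contact sphere at infinity?

In the presence of a cocompact group the answer is classical. By the work of Sampson \cite{Sa} and of Carlson and Toledo \cite{CT}, a closed locally symmetric manifold of negative curvature that is homotopy equivalent to a compact K\"ahler manifold is a ball quotient. These proofs integrate a Bochner formula over the compact quotient, and they give nothing in its absence. Our main result removes the group.

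A metric space is \emph{uniformly contractible} if for every $R$ there is $R'$ such that each ball of radius $R$ is contractible in the concentric ball of radius $R'$.

\begin{theorem}\label{main}
Let $X$ be a complete, uniformly contractible K\"ahler manifold of complex dimension $n$, with bounded curvature and positive injectivity radius. If $X$ is quasi-isometric to a rank one symmetric space $Y$ of noncompact type, then $Y$ is the complex hyperbolic space of complex dimension $n$.

In particular, a rank one symmetric space of noncompact type is biLipschitz to a K\"ahler manifold of bounded curvature if and only if it is complex hyperbolic.
\end{theorem}

The quasi-isometry is not required to have any relation with the complex structure of $X$. The invariant that separates the spaces is the $L^p$-cohomology $H^k_p$, that is, the quotient of the closed $k$-forms in $L^p$ by the differentials of forms in $L^p$. No closure is taken.

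A K\"ahler form $\om$ is \emph{$d$-bounded} if $\om=d\theta$ for some $\theta\in L^\infty$. Gromov \cite{Gr} proved that on a complete K\"ahler manifold with $d$-bounded K\"ahler form the Laplacian is invertible on square integrable $k$-forms for $k\ne n$, so that $H^k_2=0$. This is not enough for Theorem~\ref{main}, because every even-dimensional rank one symmetric space has the same property. We determine how far from $p=2$ the vanishing persists.

\begin{theorem}\label{vanishing}
Let $(X,\om)$ be a K\"ahler manifold of bounded geometry and complex dimension $n\ge2$, with $\om$ $d$-bounded. Then $H^k_p(X)=0$ whenever
$$1\le k<n\ \text{ and }\ 2\le p<\frac{2n}{k},\qquad\text{or}\qquad n<k\le 2n\ \text{ and }\ \frac{2n}{k}<p\le 2 .$$
\end{theorem}

The thresholds $2n/k$ are the critical exponents of complex hyperbolic space, known from the work of Pansu and of Bourdon and R\'emy (see \cite{Pa2,BR}). They cannot be improved, as we check in Section~\ref{classes}. Thus the ball is extremal in each degree. The higher degrees are essential for Theorem~\ref{main}: the quaternionic and octonionic spaces satisfy the conclusion of Theorem~\ref{vanishing} for $k=1$, and we exclude them in degree $k=n-1$.

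Theorem~\ref{vanishing} is obtained in two steps. We call a smooth function $\vf>0$ on $X$ an \emph{$A$-admissible weight} if
\begin{equation}\label{admissible}
|d\vf|\le A\vf\qquad\text{and}\qquad A^{-1}\vf\,\om\le -dd^c\vf\le A\vf\,\om .
\end{equation}
The model is $(1-|z|^2)^s$ on the ball, with $0<s<1$. The first step shows that any such weight gives a weighted vanishing theorem.

\begin{proposition}\label{p1}
Let $(X,\om)$ be a complete K\"ahler manifold, $\vf$ an $A$-admissible weight, $1\le k\le 2n$ and $k\neq n$. Every closed $k$-form $\al$ with $\int|\al|^2\vf^{n-k}<\infty$ has a primitive $\tau$ such that
$$\int_X|\tau|^2\vf^{n-k}\le C(A,n)\int_X|\al|^2\vf^{n-k}.$$
\end{proposition}

The second step shows that admissible weights exist in abundance. Here $(B_i)$ is the cover of $X$ by balls of comparable size fixed in Section~\ref{bg}.

\begin{proposition}\label{p2}
Let $X$ be as in Theorem~\ref{vanishing} and let $q>n$. There is a constant $A$ such that, for every nonzero sequence $b=(b_i)\in\ell^q$ with $b_i\ge0$, some $A$-admissible weight $\vf$ satisfies
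$$\vf\ge b_i\ \text{ on } B_i\ \text{ for all } i,\qquad \|\vf\|_{L^q}\le A\|b\|_{\ell^q}.$$
\end{proposition}

Given a form in $L^p$, H\"older's inequality makes it square integrable against $\vf^{n-k}$ for suitable $\vf\in L^q$, where $q=|n-k|\,p/|p-2|$. The condition $q>n$ is exactly the restriction on $p$ in Theorem~\ref{vanishing}.

The case $k=1$ has a consequence for the visual boundaries studied in \cite{BB,CL}. The boundary of a strongly pseudoconvex domain has conformal dimension $2n$, one more than its topological dimension. The lower bound survives with no regularity at all.

\begin{corollary}\label{confdim}
Let $X$ be as in Theorem~\ref{vanishing}, and suppose that it is Gromov hyperbolic and visual. Then the Ahlfors regular conformal dimension of $\p_\infty X$ is at least $2n$. The same bound holds for every bounded convex domain in $\C^n$, $n\ge 2$, whose Kobayashi distance is Gromov hyperbolic.
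\end{corollary}

Several ingredients come from earlier work. The identity behind Proposition~\ref{p1} is a de Rham analogue of the twisted estimates of Donnelly and Fefferman \cite{DF} and of Ohsawa and Takegoshi \cite{OT}. In Proposition~\ref{p2}, Gromov's use of the bounded primitive is iterated in the manner of B\l ocki's energy estimates \cite{Bl}. Strict positivity comes from a duality argument as in Lamari \cite{La}, combined with the pointwise inequality used by Chiose \cite{Ch} and Popovici \cite{Po} on compact manifolds. The smoothing follows an idea of B\l ocki and Ko\l odziej \cite{BK}. The passage from weighted $L^2$ bounds to $L^p$ bounds is in the spirit of Rubio de Francia \cite{RdF}, and the cohomology classes on symmetric spaces are built by Pansu's method \cite{Pa3,BR}.

We do not know whether Theorem~\ref{main} holds without the curvature bound. We treat neither symmetric spaces of higher rank nor the endpoints $p=2n/k$.

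\section{Preliminaries}

Manifolds are connected. We set $d^c=i(\bar\p-\p)$, so that $du\wedge d^cu\ge0$ for real $u$. A function $u$ is \emph{plurisuperharmonic} if $-u$ is plurisubharmonic. Unless otherwise stated, lengths are measured with $\om$ and functions are integrated against $\om^n$. On a complete manifold we denote by $\eta_R$ cutoff functions with compact support, increasing to $1$, such that $\sup|d\eta_R|\to0$ as $R\to\infty$.

\subsection{Bounded geometry}\label{bg}
A K\"ahler manifold has \emph{bounded geometry} if it is complete and every point is the center of a holomorphic chart onto $B(0,10)\subset\C^n$ in which the metric is comparable to the Euclidean one and has bounded derivatives of each order, with constants independent of the point.

Suppose that a complete K\"ahler metric has bounded curvature and that its unit balls have volume bounded below. Then it is uniformly equivalent to a K\"ahler metric of bounded geometry. Indeed, Shi's flow \cite{Shi} gives an equivalent K\"ahler metric with all covariant derivatives of the curvature bounded. Its injectivity radius is positive by \cite{CGT}, and the charts are constructed in \cite{WY}.

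We fix a family of such charts $z_i$, with uniformly bounded overlap, and write $B_i^r=z_i^{-1}(B(0,r))$ and $B_i=B_i^1$. The family is chosen so that the $B_i$ cover $X$. We also fix a smooth function $\chi:\C^n\to[0,1]$ with $\chi=1$ on $B(0,1)$ and $\{\chi>0\}=B(0,2)$, and set $\chi_i=\chi\circ z_i$.

\subsection{$L^p$-cohomology}
Differentials are taken in the sense of currents. We use the following invariance theorem; see \cite{Pa1,Pa2}, or combine \cite[Theorem 1.1]{BP} with the de Rham isomorphism of \cite{GKS}.

\begin{lemma}\label{qi}
Quasi-isometric, uniformly contractible Riemannian manifolds of bounded geometry have the same dimension and have isomorphic spaces $H^k_p$, for all $k$ and all $1\le p\le\infty$.
\end{lemma}

The statement about dimensions holds because such manifolds are properly homotopy equivalent.

It is convenient to measure forms locally in $L^2$. For $1<p<\infty$ let $\cL^p$ be the space of forms for which
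$$N_p(\al):=\Big(\sum_i\|\al\|_{L^2(B_i)}^p\Big)^{1/p}<\infty .$$
The dual of $\cL^{p}$ under the wedge pairing is $\cL^{p'}$, where $1/p+1/p'=1$.

\begin{lemma}\label{amalgam}
Let $X$ have bounded geometry. If every closed $k$-form in $\cL^p$ has a primitive in $\cL^p$, then $H^k_p(X)=0$.
\end{lemma}

\begin{proof}
For $0<t\le1$, the heat kernel on forms and its first derivatives satisfy Gaussian bounds, the latter with an extra factor $t^{-1/2}$; see \cite{CGT,BE}. The volume of balls grows at most exponentially. Hence $P=e^{-\Delta}$ maps each of the spaces $L^p$ and $\cL^p$ into both of them, and $K=\int_0^1d^*e^{-t\Delta}dt$ is bounded on $L^p$. By approximation, $dP=Pd$ on forms that lie in one of these spaces together with their differentials, and $\al=P\al+dK\al$ for closed $\al\in L^p$.

For such an $\al$, write $P\al=d\tau$ with $\tau\in\cL^p$. Then
$$\al=P^2\al+d(K\al+KP\al)=d(P\tau+K\al+KP\al),$$
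and the last primitive is in $L^p$.
\end{proof}

\subsection{The complex Monge--Amp\`ere equation}
We rely on the following theorem of Cheng and Yau \cite[Theorem 4.4]{CY}; see also \cite{WY}. Let $(X,\om)$ have bounded geometry, let $\kappa>0$, and let $F$ be smooth with compact support. Then there is a function $u$, bounded together with its derivatives of each order, such that $\om+dd^cu$ is uniformly equivalent to $\om$ and $(\om+dd^cu)^n=e^{\kappa u+F}\om^n$.

We also use the Omori--Yau maximum principle. If $w$ is a bounded $C^2$ function on $X$, there is a sequence of points along which $w\to\sup w$ and $dd^cw\le o(1)\,\om$.

\subsection{Rank one symmetric spaces}\label{rankone}
Such a space is, up to scale, $Y=N\times\R$ with the metric $dt^2+e^{2t}g_1+e^{4t}g_2$. Here $N$ is a nilpotent Lie group with graded Lie algebra $\fn_1\oplus\fn_2$, and $g_j$ is a left-invariant metric on $\fn_j$. Covectors dual to $\fn_j$ have \emph{weight} $j$, and weights add under wedge products. An invariant form of weight $w$ has length comparable to $e^{-wt}$. The volume element grows like $e^{Qt}$, where $Q=\dim\fn_1+2\dim\fn_2$. When $\dim Y=2n$ the possibilities are the following.
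$$
\begin{array}{l|cccc}
Y&n&\dim\fn_1&\dim\fn_2&Q\\ \hline
\text{real}&n&2n-1&0&2n-1\\
\text{complex}&n&2n-2&1&2n\\
\text{quaternionic, } m\ge2&2m&4m-4&3&4m+2\\
\text{octonionic}&8&8&7&22
\end{array}
$$

The next fact is well known.

\begin{lemma}\label{linfty}
$H^2_\infty(Y)=0$.
\end{lemma}

\begin{proof}
Let $\Phi_s(x,t)=(x,t-s)$, and let $\al$ be a bounded closed $2$-form. For $s\ge0$, both $\Phi_s^*\al$ and $\Phi_s^*(\iota_{\p_t}\al)$ are $O(e^{-s})$. By Cartan's formula, $\int_0^\infty\Phi_s^*(\iota_{\p_t}\al)\,ds$ is a bounded primitive of $\al$.
\end{proof}

\section{Weighted K\"ahler identities}

Let $\vf$ be an $A$-admissible weight. Then $\beta=-dd^c\vf$ is a K\"ahler form, in general incomplete. \emph{In this section all norms, adjoints and integrals refer to $\beta$}, unless $\om$ is indicated. We write $L=\beta\wedge\cdot$ and $\Lambda=L^*$. By \eqref{admissible},
\begin{equation}\label{scale}
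|d\vf|^2\le C\vf,\qquad \vf\,|d\eta_R|^2\le C|d\eta_R|^2_\om,\qquad |v|^2\beta^n\approx\vf^{n-j}|v|_\om^2\,\om^n
\end{equation}
for every $j$-form $v$. The constants depend only on $A$ and $n$. It suffices to consider real forms.

\subsection{The basic estimate}

\begin{lemma}\label{twisted}
Let $v$ be a $k$-form, $k\ne n$, such that $v$, $\sqrt\vf\,dv$ and $\sqrt\vf\,d^*v$ are square integrable. Then
$$\|v\|^2\le C(A,n)\int\vf\,\big(|dv|^2+|d^*v|^2\big).$$
\end{lemma}

\begin{proof}
By the second inequality in \eqref{scale} and Friedrichs' lemma, we may assume that $v$ is smooth with compact support. Let $E=d\vf\wedge\cdot$ and $G=d^c\vf\wedge\cdot$. Since $dd^c\vf=-\beta$, we have
\begin{equation}\label{anti}
dG+Gd=-L,\qquad d^*G^*+G^*d^*=-\Lambda .
\end{equation}
The K\"ahler identities \cite[Chapter VI]{De} give
$$d^c=Ld^*-d^*L,\qquad d^{c*}=d\Lambda-\Lambda d,\qquad dd^*+d^*d=d^cd^{c*}+d^{c*}d^c=\Delta .$$
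Computing $\langle\Delta v,\vf v\rangle$ from the two expressions for $\Delta$, we get
\begin{multline}\label{twoways}
\int\vf\big(|dv|^2+|d^*v|^2\big)+\langle dv,Ev\rangle-\langle d^*v,E^*v\rangle\\
=\int\vf\big(|d^cv|^2+|d^{c*}v|^2\big)+\langle d^cv,Gv\rangle-\langle d^{c*}v,G^*v\rangle .
\end{multline}
In the last two terms we move one derivative across the inner product and use \eqref{anti}:
\begin{align*}
\langle d^cv,Gv\rangle&=\langle Ld^*v,Gv\rangle-\langle Lv,dGv\rangle
=\|Lv\|^2+\langle Lv,Gdv\rangle+\langle Ld^*v,Gv\rangle,\\
-\langle d^{c*}v,G^*v\rangle&=\langle\Lambda dv,G^*v\rangle-\langle\Lambda v,d^*G^*v\rangle
=\|\Lambda v\|^2+\langle\Lambda v,G^*d^*v\rangle+\langle\Lambda dv,G^*v\rangle .
\end{align*}
Insert these in \eqref{twoways} and drop the nonnegative integral on its right-hand side. This gives
$$\|Lv\|^2+\|\Lambda v\|^2\le\int\vf\big(|dv|^2+|d^*v|^2\big)+C(n)\int|d\vf|\,|v|\,\big(|dv|+|d^*v|\big).$$
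Since $\|Lv\|^2-\|\Lambda v\|^2=(n-k)\|v\|^2$, the left-hand side is at least $\|v\|^2$. The bound $|d\vf|^2\le C\vf$ and the Cauchy--Schwarz inequality complete the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{p1}}
Consider the Hilbert spaces $\mathcal H_{k-1},\mathcal H_k,\mathcal H_{k+1}$ of forms of degrees $k-1,k,k+1$, with squared norms
$$\int\vf^{-1}|\cdot|^2,\qquad\int|\cdot|^2,\qquad\int\vf\,|\cdot|^2 .$$
By \eqref{scale}, each of the three is comparable to $\int|\cdot|^2_\om\,\vf^{n-k}\om^n$.

Let $D:\mathcal H_{k-1}\to\mathcal H_k$ be the maximal closed extension of $d$. Its range lies in the closed subspace $\mathcal Z\subset\mathcal H_k$ of closed forms. If $v$ is in the domain of $D^*$, then $D^*v=\vf\,d^*v$ as currents, and the squared norm of $D^*v$ is $\int\vf|d^*v|^2$. Lemma~\ref{twisted} therefore gives $\|v\|\le C\|D^*v\|$ for all $v\in\mathcal Z$ in the domain of $D^*$. Hence $D$ maps onto $\mathcal Z$, and each $\al\in\mathcal Z$ has a preimage of norm at most $C\|\al\|$. \qed

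\section{Construction of admissible weights}

Throughout this section $(X,\om)$ is as in Theorem~\ref{vanishing}, and $\om=d\theta$ with $\theta\in L^\infty$.

\subsection{Lemmata}
The first two lemmata concern an auxiliary Monge--Amp\`ere equation. The third produces plurisuperharmonic majorants, and the fourth prepares their smoothing.

\begin{lemma}\label{solve}
Let $\e>0$, and let $f\ge0$ be smooth, compactly supported and not identically zero. There is a unique function $\phi$, bounded with all its derivatives, such that $\gamma:=\e\om-dd^c\phi$ is uniformly equivalent to $\om$ and
\begin{equation}\label{MA}
\gamma^n=e^{-\e\phi}(\e^n+f)\,\om^n .
\end{equation}
It is positive and integrable. It is nondecreasing in $f$, and depends continuously on $f$ in the uniform norm.
\end{lemma}

\begin{proof}
Existence is the theorem of Cheng and Yau for $u=-\phi/\e$. Let $\phi,\phi'$ correspond to $f,f'$, where we allow $f=0$ and $\phi=0$. The maximum principle applied to $\phi-\phi'$ gives
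$$\e\sup(\phi-\phi')\le\sup\log\frac{\e^n+f}{\e^n+f'} .$$
This proves uniqueness, monotonicity, continuity and nonnegativity.

The form $S=\sum_{j=0}^{n-1}\gamma^j\wedge(\e\om)^{n-1-j}$ is closed and uniformly equivalent to $\om^{n-1}$. Equation \eqref{MA} can be written as
\begin{equation}\label{linear}
-dd^c\phi\wedge S+V\phi\,\om^n=e^{-\e\phi}f\,\om^n,\qquad V=\e^n\,\frac{1-e^{-\e\phi}}{\phi},
\end{equation}
where $V$ is smooth and $\inf V>0$. The strong maximum principle gives $\phi>0$.

Now regard $S$, $V$ and the right-hand side of \eqref{linear} as given. Solve this linear equation with zero boundary values on an exhaustion of $X$ by smooth relatively compact domains. The solutions $\phi_j$ increase and satisfy $0\le\phi_j\le\phi$. By Stokes' theorem, $\int V\phi_j\le\int f$. The bounded function $w=\phi-\lim\phi_j\ge0$ solves $dd^cw\wedge S=Vw\,\om^n$, so it vanishes by the Omori--Yau principle. Thus $\phi\in L^1$.
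\end{proof}

\begin{lemma}\label{energy}
For each $a>0$ there is a constant $C$, depending only on $a$, $n$ and $\|\theta\|_\infty$, such that the solution of \eqref{MA} satisfies
$$\int\phi^{n+a}\,\om^n+\int\phi^{1+a}\,\gamma^{n-1}\wedge\om\le C\int\phi^af\,\om^n .$$
\end{lemma}

\begin{proof}
Multiply \eqref{linear} by $\eta_R^2\phi^a$, integrate by parts and apply the Cauchy--Schwarz inequality. This gives
$$\frac a2\int\eta_R^2\,\phi^{a-1}d\phi\wedge d^c\phi\wedge S\le\int\phi^af\,\om^n+\frac2a\int\phi^{1+a}d\eta_R\wedge d^c\eta_R\wedge S .$$
The last term tends to zero because $\phi\in L^1\cap L^\infty$.

For $0\le j\le n-1$ set $S_j=\gamma^j\wedge\om^{n-1-j}$ and $s_j=n+a-j$, and define
$$I_j=\int\phi^{s_j}\om\wedge S_j,\qquad E_j=\int\phi^{s_j-2}d\phi\wedge d^c\phi\wedge S_j .$$
The preceding estimate shows that all these integrals are finite. Since $S\ge S_{n-1}$, it also gives
\begin{equation}\label{top}
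E_{n-1}\le\frac2a\int\phi^af\,\om^n .
\end{equation}

In the two integrations by parts that follow, the error caused by $\eta_R$ is $O(\sup|d\eta_R|\int\phi)$, which tends to zero. First, $S_j$ is closed and positive and $\om=d\theta$, so
$$I_j=-s_j\int\phi^{s_j-1}d\phi\wedge\theta\wedge S_j\le C\,E_j^{1/2}I_j^{1/2}.$$
Here we used the Cauchy--Schwarz inequality for the Hermitian form defined by $S_j$, together with $i\theta^{1,0}\wedge\theta^{0,1}\le C\|\theta\|_\infty^2\om$. Hence $I_j\le CE_j$. Second, for $j\le n-2$,
$$(s_j-1)E_j=\int\phi^{s_j-1}(\gamma-\e\om)\wedge S_j\le I_{j+1}.$$
Therefore $I_0\le CI_{n-1}\le CE_{n-1}$, and \eqref{top} gives the claim.
\end{proof}

\begin{lemma}\label{majorant}
Let $q>n$ and let $b\in\ell^q$ be nonnegative and nonzero. There is a positive plurisuperharmonic function $u$ on $X$ such that
\begin{equation}\label{K}
\int_{B_i^2}u\ge b_i\ \text{ for all } i,\qquad \|u\|_{L^q}\le C\|b\|_{\ell^q}.
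\end{equation}
If $q=n+1$, one can require in addition that $dd^cu\le-c\,u\,\om$ as currents. The constants $C$ and $c>0$ depend only on $X$ and $q$.
\end{lemma}

\begin{proof}
A nonnegative plurisuperharmonic function that is not identically zero is positive. The other requirements are preserved under weak limits in $L^q$. We may therefore assume that $b$ is finitely supported and, by homogeneity, that $\|b\|_{\ell^q}=1$. Put $g=\sum b_i\chi_i$, so that $\|g\|_{L^q}\le C$.

\smallskip\noindent\emph{The first assertion.}
Solve \eqref{MA} with $f=g^n$, and take $a=q-n$ in Lemma~\ref{energy}. By H\"older's inequality, $\|\phi\|_{L^q}^q\le C\|\phi\|_{L^q}^{q-n}$. Hence $\|\phi\|_{L^q}\le C$, uniformly in $\e$.

On $B_i$ the arithmetic-geometric mean inequality gives $\gamma\wedge\om^{n-1}\ge b_i(1-\e\phi)\,\om^n$. Consequently
\begin{equation}\label{lower}
b_i\int_{B_i}(1-\e\phi)\le\int\chi_i\,\gamma\wedge\om^{n-1}\le C\e+C\int_{B_i^2}\phi .
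\end{equation}
Let $u$ be a weak limit of $\phi$ along a sequence $\e\to0$. Then $u\ge0$ and $dd^cu\le0$, and a fixed multiple of $u$ satisfies \eqref{K}.

\smallskip\noindent\emph{The second assertion, for one test form.}
Let $q=n+1$. Let $T\ne0$ be a smooth, compactly supported, positive $(n-1,n-1)$-form, and put $\mu=\om\wedge T$. For $\lambda\ge0$ solve \eqref{MA} with
$$f\om^n=g^n\om^n+\lambda\mu .$$
By Lemma~\ref{solve}, the number $m=\int\phi\,\mu$ is positive, continuous and nondecreasing in $\lambda$. So for each $\e$ we can choose $\lambda$ with $\lambda m=1$. Then $\int\phi f\le C\|\phi\|_{L^q}+1$, and Lemma~\ref{energy} with $a=1$ gives
\begin{equation}\label{unif}
\|\phi\|_{L^q}\le C,\qquad\int\phi^2\gamma^{n-1}\wedge\om\le C .
\end{equation}
These constants do not depend on $\e$, $b$ or $T$. Inequality \eqref{lower} still holds.

Identify forms of top degree with their densities. At every point we have
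\begin{equation}\label{pointwise}
(\gamma\wedge T)\,(n\gamma^{n-1}\wedge\om)\ge\gamma^n\,(\om\wedge T).
\end{equation}
Indeed, diagonalize $\gamma$ with respect to $\om$, with eigenvalues $\gamma_j>0$, and let $T_j\ge0$ be the corresponding diagonal entries of $T$. Then \eqref{pointwise} reads $(\sum\gamma_jT_j)(\sum\gamma_j^{-1})\ge\sum T_j$.

Since $\gamma^n\ge\lambda e^{-\e\phi}\mu$, it follows from \eqref{pointwise}, the Cauchy--Schwarz inequality and \eqref{unif} that
$$\lambda\Big(\int\phi\,e^{-\e\phi/2}\mu\Big)^2\le n\int\gamma\wedge T\int\phi^2\gamma^{n-1}\wedge\om\le C\int\gamma\wedge T .$$
We have $\int\phi e^{-\e\phi/2}\mu\ge m-\frac\e2\int\phi^2\mu$ and $\lambda=1/m$. So the left-hand side is at least $m-\e\int\phi^2\mu$. Moreover $\int\gamma\wedge T=\e\int\mu-\int\phi\,dd^cT$. For fixed $T$, the integral $\int\phi^2\mu$ stays bounded by \eqref{unif}. Passing to a weak limit as $\e\to0$, and multiplying by a fixed constant, we obtain $u\ge0$ that satisfies \eqref{K} and
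\begin{equation}\label{oneT}
\ell_T(u):=\int u\,\big(dd^cT+c\,\om\wedge T\big)\le0 .
\end{equation}
The constant $c>0$ does not depend on $T$ or $b$.

\smallskip\noindent\emph{The second assertion, for all test forms.}
The set $\mathcal K$ of nonnegative functions satisfying \eqref{K} is convex and weakly compact in $L^{n+1}$. Given positive test forms $T^1,\dots,T^r$, consider the image of $\mathcal K$ under $(\ell_{T^1},\dots,\ell_{T^r})$. If it missed $(-\infty,0]^r$, separation in $\R^r$ would give $T=\sum t_jT^j$, with $t_j\ge0$, such that $\ell_T>0$ on $\mathcal K$. This contradicts \eqref{oneT}. By compactness, a single $u\in\mathcal K$ satisfies \eqref{oneT} for every $T$. This is the inequality $dd^cu\le-cu\om$.
\end{proof}

Fix a radial mollifier supported in the unit ball of $\C^n$. For a locally integrable $u$ and $0<r<1/3$, let $u_{i,r}$ be its mollification at scale $r$ in the chart $z_i$. This is a smooth function on $B_i^3$.

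\begin{lemma}\label{mollify}
Let $u$ be positive and plurisuperharmonic on $X$. On $B_i^2$ one has
\begin{equation}\label{mollbounds}
C^{-1}\int_{B_i^2}u\le u_{i,r}\le C_r\int_{B_i^3}u,\qquad |\nabla u_{i,r}|+|\nabla^2u_{i,r}|\le C_r\,u_{i,r}.
\end{equation}
Moreover $u_{i,r}/u_{j,r}\to1$ on $B_i^2\cap B_j^2$ as $r\to0$. The constants and the convergence are uniform in $u$, $i$ and $j$.
\end{lemma}

\begin{proof}
Work in the chart $z_i$. For $|y|<3$, the value $u(y)$ is at least the mean of $u$ over $B(y,5)\supset B(0,2)$. This gives the lower bound in \eqref{mollbounds}, and the upper bound is clear.

Fix $x\in B^2_i$ and let $m_i(t)=\inf_{B(x,t)}u$. If $v\ge0$ is superharmonic on $B(x,3r)$, the mean value inequality on the balls $B(y,2r)$, $y\in B(x,r)$, gives
\begin{equation}\label{harnack}
\frac1{|B(x,r)|}\int_{B(x,r)}v\le4^n\inf_{B(x,r)}v .
\end{equation}
With $v=u$, this bounds the mean of $u$ over $B(x,r)$ by $4^nu_{i,r}(x)$. The derivative estimate follows.

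Since $u$ is plurisuperharmonic, $m_i$ is a positive, nonincreasing, concave function of $\log t$. Hence, for $a>1$ and $ar<1$,
\begin{equation}\label{concave}
m_i(r)\ge m_i(ar)\ge\Big(1-\frac{\log a}{\log(1/r)}\Big)m_i(r).
\end{equation}
Apply \eqref{harnack} to $v=u-m_i(3r)$. It yields
$$m_i(r)\le u_{i,r}(x)\le m_i(3r)+C\big(m_i(r)-m_i(3r)\big),$$
so $u_{i,r}(x)/m_i(r)\to1$ uniformly. Small balls centered at $x$ in two different charts contain each other after dilation by a fixed factor. By \eqref{concave}, $m_i(r)/m_j(r)\to1$ uniformly as well.
\end{proof}

\subsection{Proof of Proposition~\ref{p2}}
Choose $q_1\in(n,q)$ and set $q_2=n+1$. Since $q_1<q$, there are $s,t>0$ with
$$\frac s{q_1}+\frac t{q_2}=\frac1q,\qquad s+t<1 .$$
Lemma~\ref{majorant} gives a function $u$ for the sequence $b^{q/q_1}\in\ell^{q_1}$. It also gives a function $v$ for $b^{q/q_2}\in\ell^{q_2}$, with $dd^cv\le-cv\om$. On $B_i^3$ define
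$$\psi_i=-s\log u_{i,r}-t\log v_{i,r},$$
with $r$ to be chosen below.

For a real $1$-form $\xi$ write $\mathcal Q(\xi)=2i\,\xi^{1,0}\wedge\xi^{0,1}$, so that $\mathcal Q(d\psi)=d\psi\wedge d^c\psi$. In each chart $\om$ is comparable to a form with constant coefficients. Therefore $dd^cu_{i,r}\le0$ and $dd^cv_{i,r}\le-c'v_{i,r}\om$, with $c'>0$ independent of $r$. By the convexity of $\mathcal Q$,
\begin{equation}\label{local}
dd^c\psi_i\ge c_1\om+\kappa\,\mathcal Q(d\psi_i),\qquad c_1=tc',\quad\kappa=\frac1{s+t}>1 .
\end{equation}

Let $M$ be a large constant. By Lemma~\ref{mollify} we can choose $r$, depending on $M$ but not on $b$, so that $|\psi_i-\psi_j|\le1/M$ on $B_i^2\cap B_j^2$. Set
$$\psi=\frac1M\log\sum_i\chi_i^2e^{M\psi_i},\qquad \pi_i=\chi_i^2e^{M(\psi_i-\psi)} .$$
Then $\psi$ is smooth and $\sum\pi_i=1$. Also $\pi_i\le e\chi_i^2$, because at each point some $\chi_j$ equals $1$.

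Consider a point near which every $\chi_i$ is either positive or identically zero. Such points are dense. With $h_i=\psi_i+2M^{-1}\log\chi_i$, and summing over the indices with $\chi_i>0$, we have
$$d\psi=\sum\pi_i\,dh_i,\qquad dd^c\psi\ge\sum\pi_i\,dd^ch_i .$$
The forms $\chi_i^2\,d\log\chi_i$ and $\chi_i^2\,dd^c\log\chi_i$ are uniformly bounded. Put $\xi=\sum\pi_id\psi_i$. Then $|d\psi-\xi|\le C/M$, and \eqref{local} gives
$$dd^c\psi\ge\Big(c_1-\frac CM\Big)\om+\kappa\,\mathcal Q(\xi).$$
Since $\kappa>1$, we also have $\mathcal Q(d\psi)\le\kappa\mathcal Q(\xi)+CM^{-2}\om$. Here $C$ is independent of $M$ and $r$. We now fix $M$ so large that
\begin{equation}\label{global}
dd^c\psi\ge\frac{c_1}2\,\om+d\psi\wedge d^c\psi .
\end{equation}
By continuity \eqref{global} holds on all of $X$.

By \eqref{mollbounds}, the first two derivatives of $\psi$ are bounded independently of $b$, and $|\psi-\psi_i|\le C$ on $B_i$. Since
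$$-dd^ce^{-\psi}=e^{-\psi}\big(dd^c\psi-d\psi\wedge d^c\psi\big),$$
the weight $e^{-\psi}$ is $A$-admissible with $A$ independent of $b$. On $B_i$, \eqref{mollbounds} and \eqref{K} give
$$C^{-1}b_i=C^{-1}b_i^{sq/q_1}b_i^{tq/q_2}\le e^{-\psi}\le C\Big(\int_{B_i^3}u\Big)^s\Big(\int_{B_i^3}v\Big)^t .$$
By H\"older's inequality and bounded overlap,
$$\|e^{-\psi}\|_{L^q}\le C\|u\|_{L^{q_1}}^s\|v\|_{L^{q_2}}^t\le C\|b\|_{\ell^q}.$$
A fixed multiple of $e^{-\psi}$ is the required weight. \qed

\section{$L^p$-cohomology and proof of the main result}

\subsection{Proof of Theorem~\ref{vanishing}}
The case $p=2$ is Gromov's theorem \cite{Gr}. Assume $p\ne2$ and set
$$m=|n-k|,\qquad q=\frac{mp}{|p-2|}.$$
In both ranges of the statement, $q>n$. By Lemma~\ref{amalgam} it suffices to find a primitive in $\cL^p$ for a nonzero closed $k$-form $\al\in\cL^p$. Let $a_i=\|\al\|_{L^2(B_i)}$, and normalize so that $\sum a_i^p=1$.

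We shall apply Proposition~\ref{p2} to sequences with $\|b\|_{\ell^q}=1$. Since $|d\log\vf|\le A$, the numbers $\vf_i=\sup_{B_i}\vf$ then satisfy $\sum\vf_i^q\le C$.

\smallskip\noindent\emph{The case $k>n$.}
Take $b_i=a_i^{(2-p)/m}$. Then $\int|\al|^2\vf^{-m}\le\sum a_i^p=1$. Proposition~\ref{p1} gives a primitive $\tau$ with $\int|\tau|^2\vf^{-m}\le C$. With $t_i=\|\tau\|_{L^2(B_i)}$, H\"older's inequality yields
$$\sum t_i^p\le\Big(\sum t_i^2\vf_i^{-m}\Big)^{p/2}\Big(\sum\vf_i^q\Big)^{1-p/2}\le C .$$

\smallskip\noindent\emph{The case $k<n$.}
For every weight as above,
$$\int|\al|^2\vf^m\le\Big(\sum a_i^p\Big)^{2/p}\Big(\sum\vf_i^q\Big)^{1-2/p}\le C .$$
So $\al$ has a primitive $\tau_\vf$ with $\int|\tau_\vf|^2\vf^m\le C$. We claim that
\begin{equation}\label{dual}
\Big|\int\al\wedge\sigma\Big|\le C\,N_{p'}(d\sigma)
\end{equation}
for every smooth compactly supported $(2n-k)$-form $\sigma$.

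If $d\sigma=0$, this follows from the existence of a primitive. Otherwise normalize so that $N_{p'}(d\sigma)=1$, and take $b_i=\|d\sigma\|_{L^2(B_i)}^{(2-p')/m}$. Since $q(2-p')/m=p'$, we have $\|b\|_{\ell^q}=1$. The corresponding weight satisfies $\int|d\sigma|^2\vf^{-m}\le1$. Thus
$$\Big|\int\al\wedge\sigma\Big|=\Big|\int\tau_\vf\wedge d\sigma\Big|\le C\Big(\int|\tau_\vf|^2\vf^m\Big)^{1/2}\Big(\int|d\sigma|^2\vf^{-m}\Big)^{1/2}\le C,$$
which proves \eqref{dual}. By the Hahn--Banach theorem, the functional $d\sigma\mapsto\int\al\wedge\sigma$ is represented by a form in $\cL^p$. Up to sign, this form is a primitive of $\al$. \qed

\subsection{Cohomology classes on symmetric spaces}\label{classes}
We use the notation of Section~\ref{rankone}. Forms may have complex coefficients.

\begin{lemma}\label{nonvanishing}
Let $\zeta,\zeta'$ be closed left-invariant forms on $N$, each of pure weight, where $\zeta$ has degree $k-1$ and weight $w$. Suppose that $\xi\wedge\zeta\wedge\zeta'$ is a nonzero form of top degree for some invariant $1$-form $\xi$ of weight one. Then
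$$H^k_p(Y)\ne0\quad\text{and}\quad H^{\dim Y-k}_{p'}(Y)\neq0\qquad\text{for}\qquad\frac Q{w+1}<p<\frac Qw,$$
where $Q/0=\infty$.
\end{lemma}

\begin{proof}
There is a nonzero left-invariant complex vector field $Z$ such that, for every function $f$, one has $df\wedge\zeta\wedge\zeta'=(Zf)\,\mathrm{vol}_N$. Choose $f\in C_c^\infty(N)$ with $Zf\not\equiv0$, and put $f'=\overline{Zf}$. Let $h(t)$ be smooth, equal to $0$ for $t\le0$ and to $1$ for $t\ge1$. Set
$$\al=d(hf\zeta),\qquad\sigma=d(hf'\zeta').$$
The weight of $\zeta'$ is $Q-w-1$. For $t\ge1$ we have $\al=df\wedge\zeta$ and $\sigma=df'\wedge\zeta'$, so that
$$|\al|\le Ce^{-(w+1)t},\qquad|\sigma|\le Ce^{-(Q-w)t}.$$
In the stated range, $\al\in L^p$ and $\sigma\in L^{p'}$. By Stokes' theorem,
$$\int_Y\al\wedge\sigma=\pm\int_Nf'\,df\wedge\zeta\wedge\zeta'=\pm\int_N|Zf|^2\,\mathrm{vol}_N\ne0 .$$
If $\al=d\tau$ with $\tau\in L^p$, this integral would equal $\pm\lim\int d\eta_R\wedge\tau\wedge\sigma=0$. The same argument applies to $\sigma$.
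\end{proof}

We now apply the lemma in each case. Invariant covectors of weight one are closed.

\smallskip\noindent\emph{Real hyperbolic space of dimension $2n$.}
Take $\zeta=1$, and let $\zeta'$ be the product of all but one of the elements of a basis of covectors. We obtain
\begin{equation}\label{real}
H^1_p(Y)\ne0\qquad\text{for } p>2n-1 .
\end{equation}

\smallskip\noindent\emph{Quaternionic hyperbolic space, $n=2m\ge4$.}
Diagonalize a circle in the group $Sp(1)$ of automorphisms of $\fn$. The complexified dual of $\fn_1$ has a basis $x_j,y_j$, $1\le j\le2m-2$, on which the circle acts with characters $1$ and $-1$ respectively. That of $\fn_2$ has a basis $a_+,a_0,a_-$ with characters $2,0,-2$. By equivariance, $da_+$ is a combination of the forms $x_j\wedge x_l$, and every term of $da_0$ and $da_-$ contains some $y_l$. Hence
$$\zeta=a_+\wedge x_2\wedge\dots\wedge x_{2m-2},\qquad\zeta'=a_0\wedge a_-\wedge y_1\wedge\dots\wedge y_{2m-2}$$
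are closed, and we can take $\xi=x_1$. Here $k=2m-1=n-1$ and $w=2m-1$, so
\begin{equation}\label{quat}
H^{n-1}_p(Y)\ne0\qquad\text{for }\ 2+\frac1m<p<\frac{4m+2}{2m-1}.
\end{equation}

\smallskip\noindent\emph{The octonionic plane, $n=8$.}
The group $Spin(7)$ acts on $\fn_1$ by the spin representation and on $\fn_2$ by the vector representation. Diagonalize a maximal torus. The complexified dual of $\fn_1$ has a basis $x_0,x_1,x_2,x_3$ with characters
$$\tfrac12(1,1,1),\quad\tfrac12(-1,1,1),\quad\tfrac12(1,-1,1),\quad\tfrac12(1,1,-1),$$
together with $y_0,\dots,y_3$ with the opposite characters. That of $\fn_2$ has a basis $a_0,a_{\pm1},a_{\pm2},a_{\pm3}$ with characters $0,\pm e_1,\pm e_2,\pm e_3$. If $\{j,l,r\}=\{1,2,3\}$, equivariance shows that $da_j$ is a combination of $x_0\wedge y_j$ and $x_l\wedge x_r$. It also shows that every term of $da_0$ and $da_{-j}$ contains one of $y_0,\dots,y_3$. Therefore
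\begin{align*}
\zeta&=a_1\wedge a_2\wedge a_3\wedge x_0\wedge x_2\wedge x_3,\\
\zeta'&=a_0\wedge a_{-1}\wedge a_{-2}\wedge a_{-3}\wedge y_0\wedge y_1\wedge y_2\wedge y_3
\end{align*}
are closed, and again $\xi=x_1$. Here $k=7$ and $w=9$, so
\begin{equation}\label{oct}
H^7_p(Y)\ne0\qquad\text{for }\ \frac{11}5<p<\frac{22}9 .
\end{equation}

\smallskip\noindent\emph{Complex hyperbolic space.}
There is a basis of covectors $x_j,y_j,a$, $1\le j\le n-1$, with $da=\sum x_j\wedge y_j$. For $1\le k<n$ take $\zeta=x_1\wedge\dots\wedge x_{k-1}$ and $\xi=x_k$, and let $\zeta'$ be the product of the remaining covectors. Then $H^k_p(Y)$ and $H^{2n-k}_{p'}(Y)$ are nonzero for $2n/k<p<2n/(k-1)$. Thus none of the thresholds in Theorem~\ref{vanishing} can be improved. (For $k=2n$ the threshold is $p=1$.)

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{main}]
By Section~\ref{bg} we may replace the metric of $X$ by a uniformly equivalent K\"ahler metric $\om$ of bounded geometry. By Lemma~\ref{qi}, $\dim Y=2n$. If $n=1$, then $Y$ is the complex hyperbolic line, so assume $n\ge2$.

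Lemmata~\ref{qi} and \ref{linfty} give $H^2_\infty(X)=0$. Hence $\om$ is $d$-bounded. By Theorem~\ref{vanishing} and Lemma~\ref{qi},
\begin{equation}\label{forbidden}
H^k_p(Y)=0\qquad\text{for }\ 1\le k<n,\quad 2\le p<\frac{2n}k .
\end{equation}

If $Y$ is real hyperbolic, then \eqref{real} contradicts \eqref{forbidden} for $2n-1<p<2n$. If $Y$ is quaternionic, then
$$2+\frac1m<2+\frac2{2m-1}=\frac{2n}{n-1},$$
so \eqref{quat} contradicts \eqref{forbidden} for $p$ slightly larger than $2+1/m$. If $Y$ is the octonionic plane, then $11/5<16/7$, so \eqref{oct} contradicts \eqref{forbidden} for $p$ slightly larger than $11/5$. Thus $Y$ is complex hyperbolic.

Finally, a manifold that is biLipschitz to $Y$ is complete and uniformly contractible, and its unit balls have volume bounded below. If its curvature is bounded, its injectivity radius is positive by \cite{CGT}, and the first part applies. Conversely, complex hyperbolic space is K\"ahler.
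\end{proof}

\begin{proof}[Proof of Corollary~\ref{confdim}]
Recall that $X$ is \emph{visual} if every point lies within a fixed distance of a geodesic ray from a base point. Suppose that the quasisymmetry class of the visual metrics contains an Ahlfors $Q$-regular metric with $0<Q<2n$. Then $X$ is quasi-isometric to the hyperbolic filling of $\p_\infty X$ with this metric \cite{BS,BP}. The filling is a graph of bounded degree with $O(2^{jQ})$ vertices at level $j$.

As in \cite{BP}, a nonconstant Lipschitz function on $\p_\infty X$ extends to the filling with increments $O(2^{-j})$ at level $j$. Fix $p$ with $\max(2,Q)<p<2n$. A partition of unity transfers the extension to a smooth function $u$ on $X$ such that $du\in L^p\cap L^\infty$ and $u$ has different limits along two rays. By Theorem~\ref{vanishing}, $u$ differs from a constant by a function in $L^p$. A Lipschitz function in $L^p$ tends to zero at infinity, which is a contradiction.

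Now let $D$ be a bounded convex domain, with Bergman kernel $K_D$ on the diagonal. By Frankel's compactness theorem \cite{Fr}, affine maps send the pointed domains $(D,z)$, $z\in D$, into a compact family of pointed convex domains that contain no complex line. The Bergman kernel and the Kobayashi metric vary continuously in this family, and an affine map changes $\log K_D$ only by an additive constant. Hence the Bergman metric has bounded geometry and is uniformly equivalent to the Kobayashi metric, and $d^c\log K_D$ is bounded with respect to it; compare \cite{Zi}. The segments from a fixed point of $D$ to $\p D$ are uniform quasi-geodesic rays. So $D$ is visual whenever it is Gromov hyperbolic, and the first part applies.
\end{proof}

\end{document}
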